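\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{lemma}{\bf Lemma}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\ddc{{\rm dd}^{\rm c}}
\def\dist{{\rm dist}}
\def\eps{{\varepsilon}}

\title{Locally extremal currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any complex manifold of dimension $n$, every smooth closed strictly positive form $\Omega$ of bidegree $(p,p)$, $1\leq p\leq n-1$, is a limit of strongly positive currents $T$ such that
\begin{itemize}
\item $T=\Omega+\ddc\gamma$ with $\gamma$ of class $C^{1,\alpha}$ for all $\alpha<1$ and
\item $T$ is extremal, as is its restriction to each connected open set.
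\end{itemize}
It follows that extremal currents are generic, in all these bidegrees, on Stein manifolds and on compact homogeneous K\"ahler manifolds. In bidegree $(1,1)$, we determine their closure on every compact K\"ahler manifold.
\end{abstract}

\maketitle

Let $X$ be a connected complex manifold of dimension $n\geq 2$. We fix an integer $p$ with $1\leq p\leq n-1$, and we set $q=n-p$ and $\ddc=i\partial\bar\partial$. Unless another bidegree is specified, forms and currents are real of bidegree $(p,p)$. A {\em domain} is a nonempty connected open set.

A form on $\C^n$ is {\em simple} if it equals $i\xi_1\wedge\bar\xi_1\wedge\dots\wedge i\xi_p\wedge\bar\xi_p$ for some independent linear forms $\xi_j$. Up to a positive factor, it is determined by its kernel, which is a $q$-plane. The convex cone $\cC$ generated by the simple forms is closed and has nonempty interior. A smooth form is {\em strongly positive} if its values lie in $\cC$. We call it {\em strictly positive} if they lie in the interior of $\cC$.

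We write $\cT$ for the cone of closed strongly positive currents on $X$, with the weak topology. The notation $S\leq T$ means only that $T-S$ is {\em weakly} positive. We shall use the following facts \cite[Chapter III]{d3}.
\begin{itemize}
\item If $0\leq S\leq T$, the coefficients of $S$ are measures dominated by a constant times the trace measure of $T$. In particular, they are bounded functions when $T$ is smooth. The trace mass of $T$ on a Borel set $Y$ is denoted by $\|T\|_Y$.
\item (Support theorem.) A closed weakly positive current supported on an analytic set of pure dimension $q$ is a linear combination of the currents of integration on the irreducible components.
\end{itemize}

A current $T\in\cT$ is {\em extremal on a domain} $U$ if it is nonzero on $U$ and if every closed current $S$ on $U$ with $0\leq S\leq T$ is a constant multiple of $T$. It is {\em extremal} if this holds for $U=X$. It then spans an extremal ray of $\cT$, and even of the cone of closed weakly positive currents. We say that $T$ is {\em locally extremal} if it is extremal on every domain of $X$.

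The study of extremal currents goes back to Pierre Lelong \cite{l}, who showed that irreducible analytic sets provide examples. The Krein--Milman theorem guarantees that there are enough extremal currents to generate $\cT$. It does not tell which currents are limits of extremal ones, nor which cohomology classes contain one. These are the two questions we address.

Let $\cE$ be the Fr\'echet space of real $(p-1,p-1)$-forms on $X$ that are locally of class $C^{1,\alpha}$ for every $\alpha<1$.

\begin{theorem}\label{th_main}
Let $\Omega$ be a smooth closed strictly positive form on $X$. Let $\cP$ be the closure in $\cE$ of the set of smooth forms $\gamma$ such that $\Omega+\ddc\gamma$ is strictly positive. Then, for all $\gamma$ in a dense $G_\delta$ subset of $\cP$, the current $\Omega+\ddc\gamma\in\cT$ is locally extremal.
\end{theorem}

\begin{theorem}\label{th_stein}
If $X$ is a Stein manifold or a compact homogeneous K\"ahler manifold, the locally extremal currents form a dense $G_\delta$ subset of $\cT$.
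\end{theorem}

On an arbitrary compact K\"ahler manifold $(X,\omega)$, divisors can obstruct density. A real $(1,1)$-class $\beta$ is {\em big} if it contains a K\"ahler current, that is, a closed current $T\geq\eps\omega$ with $\eps>0$. It is {\em modified nef} if, for every $\eps>0$ and every prime divisor $D$, the class $\beta+\eps\{\omega\}$ contains a positive current with zero generic Lelong number along $D$. This is one of the equivalent forms of a definition of S\'ebastien Boucksom \cite[\S3]{bo}. K\"ahler classes are big and modified nef.

\begin{theorem}\label{th_kahler}
Let $X$ be compact K\"ahler and let $p=1$.
\begin{itemize}
\item A big class contains an extremal current if and only if it is modified nef. In that case, the locally extremal currents form a dense $G_\delta$ subset of the set of positive currents in the class.
\item The closure in $\cT$ of the set of extremal currents consists exactly of the currents whose class is modified nef and of the positive multiples of prime divisors.
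\end{itemize}
\end{theorem}

For example, let $(X,\omega)$ be a complex torus with no proper subvariety of positive dimension. Theorem \ref{th_main} shows that the smooth form $\omega^p$ is a limit of cohomologous extremal currents. These currents are very diffuse. Indeed, subtracting from $\gamma\in\cE$ its affine Taylor polynomial and integrating by parts against a cutoff function, one sees that $\Omega+\ddc\gamma$ has mass $O(r^{2n-1+\alpha})$ on balls of radius $r$, for every $\alpha<1$. It therefore gives no mass to sets of Hausdorff dimension less than $2n$.

The first extremal currents that are not carried by analytic sets are due to Jean-Pierre Demailly \cite{d1}. Others come from dynamics, in the work of Nessim Sibony \cite{s}, Vincent Guedj \cite{g} and Tien-Cuong Dinh and Sibony \cite{ds}, and from tropical geometry, in the work of Farhad Babaee \cite{ba}. Romain Dujardin \cite{du} constructed positive closed currents without analytic structure in dimension two whose potentials are $C^{1,\alpha}$ for all $\alpha<1$.

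The density theorems that we know of rest on approximation by analytic cycles. In bidegree $(1,1)$, Lelong and Demailly \cite{l,d1} approximate currents by divisors on Stein manifolds, and on projective manifolds when the class lies in the real N\'eron--Severi space. Where the divisors can be taken irreducible, as on $\C^n$ or $\P^n$, extremal currents are thus dense. This method cannot reach transcendental classes. In higher codimension, approximation by cycles can fail even for rational classes, as shown by Babaee and June Huh \cite{bh} and by Karim Adiprasito and Babaee \cite{ab}. To our knowledge, it was not known that every K\"ahler class contains an extremal current, nor that extremal currents are dense on $\C^n$ in all the bidegrees considered here.

Our proof needs no subvariety of $X$. We insert rapidly oscillating periodic currents in small balls, and conclude with Baire's theorem. This combination is classical for differential inclusions \cite{dm,k}. The periodic currents are built from subtori whose union is connected in codimension one, a condition that also underlies the tropical extremality criterion of \cite{ba,bh}. Such a union is reducible, and the main step is to modify it near its crossings so that its components can no longer be separated.

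\section{Periodic currents}

We fix a Euclidean norm on the space of constant forms on $\C^n$. For $H\in\cC$, we denote by $[0,H]$ the line segment $\{cH~;~0\leq c\leq1\}$.

Let $\Lambda\subset\C^n$ be a lattice. The {\em mean} $m(S)$ of a current $S$ on $\C^n/\Lambda$ is the constant form obtained by averaging its translates. If $S$ is closed, it is cohomologous to $m(S)$. The {\em defect} of a closed strongly positive current $\Theta$ on $\C^n/\Lambda$ is
\[\Delta(\Theta)=\sup\Bigl\{\dist\bigl(m(S),[0,m(\Theta)]\bigr)~;~S\text{ closed on }\C^n/\Lambda,\ 0\leq S\leq\Theta\Bigr\}.\]
For $H\in\cC$, we set
\[\rho(H)=\inf\bigl\{\Delta(\Theta)~;~m(\Theta)=H\bigr\},\]
where the lattice is allowed to vary. The set $\{\rho=0\}$ is invariant under ${\rm GL}_n(\C)$ and under multiplication by positive constants.

\begin{lemma}\label{lem_usc}
On each torus, $\Delta$ is upper semicontinuous for the weak topology. Consequently,
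\begin{itemize}
\item the infimum defining $\rho$ may be taken over smooth forms $\Theta$ and
\item if $H_k\to H$ and $H_k-t_kH\in\cC$ for some positive numbers $t_k\to1$, then $\limsup\rho(H_k)\leq\rho(H)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\Theta_k\to\Theta$ and that the currents $S_k$ are closed with $0\leq S_k\leq\Theta_k$. Their masses are bounded. Every limit point $S$ is closed and satisfies $0\leq S\leq\Theta$. Since the mean is continuous, $\limsup\Delta(\Theta_k)\leq\Delta(\Theta)$.

For the first consequence, regularize $\Theta$ by convolution, which does not change the mean. For the second, if $\Theta$ has mean $H$, then $t_k\Theta+(H_k-t_kH)$ is closed, strongly positive, has mean $H_k$ and tends to $\Theta$.
\end{proof}

\section{The case of two planes}\label{sec_two}

Two $q$-planes of $\C^n$ are {\em adjacent} if their intersection has dimension $q-1$. There are then linear coordinates
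\[(z_1,z_2,w,t)\in\C\times\C\times\C^{q-1}\times\C^{p-1}\]
in which they are given by $\{z_1=0,\ t=0\}$ and $\{z_2=0,\ t=0\}$. The variable $w$ is absent if $q=1$, and $t$ is absent if $p=1$. For $l=1,2$, we write $\nu_l$ for the Euclidean volume form in the variables $(z_l,t)$. These are simple forms, and their kernels are the two planes.

\begin{proposition}\label{prop_two}
If $a_1\geq0$ and $a_2\geq0$, then $\rho(a_1\nu_1+a_2\nu_2)=0$.
\end{proposition}

\begin{proof}
The zero form being trivial, invariance reduces us to the forms $\nu_1$ and $\nu_1+\nu_2$. Let $E=\C/\Z[i]$. The divisor $\{0\}\times E+E\times\{0\}$ is ample on $E^2$. By Bertini's theorem, one of its multiples is linearly equivalent to an irreducible curve $\Gamma$. Consider the irreducible subvarieties
\[Z_1=\{0\}\times E\times E^{q-1}\times\{0\}\quad\text{and}\quad Z_2=\Gamma\times E^{q-1}\times\{0\}\]
of $E^n$. The means of $[Z_1]$ and $[Z_2]$ are positive multiples of $\nu_1$ and $\nu_1+\nu_2$. Both currents have zero defect, by the support theorem.
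\end{proof}

\section{The case of a strictly positive form}

\begin{proposition}\label{prop_rho}
If $H$ lies in the interior of $\cC$, then $\rho(H)=0$.
\end{proposition}

\begin{proof}
We work on the torus $\C^n/\Z[i]^n$. A $q$-plane is called rational if it is defined over $\Q(i)$. Its image in the torus is then a subtorus.

We first write $H$ as the mean of a union of subtori. Rational planes are dense in the Grassmannian. We may therefore choose finitely many of them whose simple forms generate a cone containing $H$ in its interior. Exchanging basis vectors one at a time, any two rational planes can be joined by a chain of rational planes in which consecutive members are adjacent. After enlarging our family, we obtain distinct planes $L_1,\dots,L_N$ such that each $L_j$ with $j\geq2$ is adjacent to some $L_{\kappa(j)}$ with $\kappa(j)<j$. The form $H$ is still interior to the cone, so it is a combination of the $N$ simple forms with all coefficients positive.

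Let $B_j$ be the subtorus tangent to $L_j$ at the origin. We define translates $A_j$ of $B_j$ inductively, starting with $A_1=B_1$. For $j\geq2$, choose a point $y_j\in A_{\kappa(j)}$ that lies
\begin{itemize}
\item outside $A_l$ for all $l<j$ with $l\neq\kappa(j)$ and
\item outside $y_l+B_j$ for $2\leq l<j$,
\end{itemize}
and set $A_j=y_j+B_j$. The choice is possible because the planes are distinct, so that only proper analytic subsets of $A_{\kappa(j)}$ are excluded. The points $y_j$ are distinct, and $y_j$ belongs to exactly two of the subtori, namely $A_{\kappa(j)}$ and $A_j$. For suitable numbers $b_j>0$, the current
\[\Theta=\sum_{j=1}^N b_j[A_j]\]
has mean $H$.

Around each $y_j$, take coordinates $(z_1,z_2,w,t)$ as in Section \ref{sec_two}, with
\[A_{\kappa(j)}=\{z_1=0,\ t=0\}\quad\text{and}\quad A_j=\{z_2=0,\ t=0\}.\]
Let $V_j$ be a small polydisc centered at $y_j$ in these coordinates. We choose the closures of the $V_j$ pairwise disjoint, with $\overline{V_j}$ disjoint from the other $N-2$ subtori. Set $V=\bigcup V_j$.

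Let $\Theta^\tau$ be the convolution of $\Theta$ with a smooth probability density supported in the ball of radius $\tau$. It has mean $H$. For small $\tau$, we have on $\overline{V_j}$
\begin{equation}\label{eq_cross}
\Theta^\tau=b_{\kappa(j)}\,a_1(z_1,t)\,\nu_1+b_j\,a_2(z_2,t)\,\nu_2,
\end{equation}
where $a_1$ and $a_2$ are the marginals of the density in the indicated variables. In particular, they have the same marginal in $t$:
\[\int a_1(z_1,t)\,dz_1=\int a_2(z_2,t)\,dz_2=:a(t).\]
Here and below, $dz_l$ under an integral sign stands for Lebesgue measure.

Assume now that $\rho(H)>d>0$, and fix a small $\tau$. For $0<\eps<1$, the form
\[T^\eps=(1-\eps)\Theta^\tau+\eps H\]
is closed, strictly positive, and has mean $H$. We claim that
\begin{equation}\label{eq_uniform}
\sup_{x\in\overline V}\rho\bigl(T^\eps(x)\bigr)\underset{\eps\to0}\longrightarrow0.
\end{equation}
Indeed, let $x_k\to x$ in $\overline V$ and $\eps_k\to0$. By \eqref{eq_cross} and the continuity of $a_1,a_2$, we have $T^{\eps_k}(x_k)-t_k\Theta^\tau(x)\in\cC$ for some $t_k\to1$. Proposition \ref{prop_two} gives $\rho\bigl(\Theta^\tau(x)\bigr)=0$, and Lemma \ref{lem_usc} gives $\rho\bigl(T^{\eps_k}(x_k)\bigr)\to0$.

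Given $\eta>0$, choose $\eps<\eta$ such that the supremum in \eqref{eq_uniform} is less than $\eta$. Apply Lemma \ref{lem_key} below to $T^\eps$ on $V$. It provides smooth closed strictly positive forms $T^\eps+\ddc\gamma_k$ on the torus. They have mean $H$, so their defects exceed $d$. Hence there are closed currents $S_k$ with
\[0\leq S_k\leq T^\eps+\ddc\gamma_k\quad\text{and}\quad\dist\bigl(m(S_k),[0,H]\bigr)>d.\]
A limit point $S^{\tau,\eta}$ of $(S_k)$ is closed and satisfies $0\leq S^{\tau,\eta}\leq T^\eps$. By Lemma \ref{lem_key},
\[\int_V\dist\bigl(S^{\tau,\eta}(x),[0,T^\eps(x)]\bigr)\,dx\leq3\eta\,|V|.\]
Let $\eta\to0$. The forms $T^\eps$ tend uniformly to $\Theta^\tau$. The functional
\[S\mapsto\int_V\dist\bigl(S(x),[0,\Theta^\tau(x)]\bigr)\,dx\]
is convex and continuous on $L^2$, hence weakly lower semicontinuous. We thus obtain a closed current $S^\tau$ such that
\begin{itemize}
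\item $0\leq S^\tau\leq\Theta^\tau$,
\item $\dist\bigl(m(S^\tau),[0,H]\bigr)\geq d$ and
\item $S^\tau(x)\in[0,\Theta^\tau(x)]$ for almost every $x\in V$.
\end{itemize}

On $V_j$, the last property means that $S^\tau=s_1\nu_1+s_2\nu_2$ with
\begin{equation}\label{eq_prop}
0\leq s_1\leq b_{\kappa(j)}a_1,\quad0\leq s_2\leq b_ja_2\quad\text{and}\quad b_ja_2\,s_1=b_{\kappa(j)}a_1\,s_2.
\end{equation}
In the equation $ds_1\wedge\nu_1+ds_2\wedge\nu_2=0$, the two terms have no monomial in common, so both vanish. Therefore $s_1$ depends only on $(z_1,t)$, and $s_2$ only on $(z_2,t)$. Integrating the equality in \eqref{eq_prop} with respect to $z_1$ and $z_2$, we get, for almost every $t$,
\[b_j\,a(t)\int s_1\,dz_1=b_{\kappa(j)}\,a(t)\int s_2\,dz_2.\]
Where $a(t)=0$, both integrals vanish by the inequalities in \eqref{eq_prop}. We may thus cancel $a(t)$ and integrate in $t$:
\begin{equation}\label{eq_weights}
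\frac1{b_{\kappa(j)}}\int s_1\,dz_1\,dt=\frac1{b_j}\int s_2\,dz_2\,dt.
\end{equation}

Finally, let $S$ be a limit point of $S^\tau$ as $\tau\to0$. It is closed and $0\leq S\leq\Theta$. By the support theorem, $S=\sum c_jb_j[A_j]$ with $0\leq c_j\leq1$. The supports of $s_1$ and $s_2$ shrink to $A_{\kappa(j)}$ and $A_j$. Hence the two sides of \eqref{eq_weights} tend to $c_{\kappa(j)}$ and $c_j$, and $c_j=c_{\kappa(j)}$ for all $j\geq2$. All the $c_j$ are therefore equal, and $m(S)\in[0,H]$. This contradicts $\dist\bigl(m(S),[0,H]\bigr)\geq d$.
\end{proof}

\section{A technical lemma}

The following lemma transfers periodic currents to a form with variable coefficients. Its proof uses only Lemma \ref{lem_usc}.

\begin{lemma}\label{lem_key}
Let $V\subset\C^n$ be a bounded open set and let $T$ be a smooth closed strictly positive form on a neighborhood of $\overline V$. Let $\eta>0$ and assume that $\rho\bigl(T(x)\bigr)<\eta$ for all $x\in V$. Then there are smooth $(p-1,p-1)$-forms $\gamma_k$, supported in a fixed compact subset of $V$, such that
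\begin{itemize}
\item $\gamma_k\to0$ in $C^{1,\alpha}$ for every $\alpha<1$,
\item $T+\ddc\gamma_k$ is strictly positive and
\item if $S_k$ is closed on $V$ with $0\leq S_k\leq T+\ddc\gamma_k$, then every limit point $S$ of $(S_k)$ satisfies
\[\int_V\dist\bigl(S(y),[0,T(y)]\bigr)\,dy\leq3\eta\,|V|.\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x\in V$ and set $H=T(x)$. By Lemma \ref{lem_usc}, some torus $\C^n/\Lambda$ carries a smooth closed strongly positive form $\Theta$ with mean $H$ and $\Delta(\Theta)<\eta$. By the $\partial\bar\partial$-lemma,
\[\Theta=H+\ddc g\]
for a smooth periodic form $g$. Using Lemma \ref{lem_usc} again, choose $\eps\in(0,1/2)$ such that
\[\Delta(\Theta+3\eps H)<\eta\quad\text{and}\quad3\eps|H|<\eta/2.\]
If $Q\Subset V$ is a sufficiently small ball centered at $x$, then for all $y\in Q$,
\begin{equation}\label{eq_ball}
T(y)-(1-\eps)H\in\cC,\quad(1+\eps)H-T(y)\in\cC\quad\text{and}\quad|T(y)-H|<\eta/2.
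\end{equation}

Let $Q'$ be a smaller concentric open ball. Let $\chi$ be a smooth function with compact support in $Q$, such that $0\leq\chi\leq1$ and $\chi=1$ on $Q'$. For $r>0$, set
\[\gamma^r(y)=(1-2\eps)\,r^2\chi(y)\,g(y/r),\]
where $g(y/r)$ means that the coefficients of $g$ are evaluated at $y/r$. The $C^{1,\alpha}$ norm of $\gamma^r$ is $O(r^{1-\alpha})$. Moreover,
\[T+\ddc\gamma^r=\bigl(T-(1-2\eps)\chi H\bigr)+(1-2\eps)\chi\,\Theta(y/r)+O(r).\]
On $Q$, the first term lies in $\eps H+\cC$ by \eqref{eq_ball}, and the second lies in $\cC$. So $T+\ddc\gamma^r$ is strictly positive for small $r$. On $Q'$ there is no error term, and
\begin{equation}\label{eq_upper}
T+\ddc\gamma^r\leq\Theta(y/r)+3\eps H.
\end{equation}

Suppose that $S^r$ is closed on $Q'$, that $0\leq S^r\leq T+\ddc\gamma^r$, and that $S^r\to S$ along some sequence $r\to0$. The coefficients of the $S^r$ are uniformly bounded functions. Let $\zeta\geq0$ be smooth with compact support in $Q'$ and integral $1$. Denoting by $v$ the covolume of $\Lambda$, we define a periodic form by
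\[R^r(u)=v\,r^{2n}\sum_{\lambda\in\Lambda}\zeta\bigl(r(u+\lambda)\bigr)\,S^r\bigl(r(u+\lambda)\bigr).\]
It has the following properties.
\begin{itemize}
\item Its mean is $\int\zeta(y)S^r(y)\,dy$.
\item The Riemann sums $v\,r^{2n}\sum_\lambda\zeta\bigl(r(u+\lambda)\bigr)$ tend uniformly to $1$. Hence, by \eqref{eq_upper}, $0\leq R^r\leq\bigl(1+o(1)\bigr)(\Theta+3\eps H)$.
\item Since $S^r$ is closed, only the derivatives of $\zeta$ contribute to $dR^r$. There are $O(r^{-2n})$ nonzero terms, each of size $O(r^{2n+1})$. Hence $dR^r=O(r)$.
\end{itemize}
A limit point of $R^r$ is thus a closed current on $\C^n/\Lambda$, lying between $0$ and $\Theta+3\eps H$, with mean $\int\zeta S$. It follows that
\[\dist\Bigl(\int\zeta(y)S(y)\,dy,\ [0,(1+3\eps)H]\Bigr)\leq\eta.\]
Letting $\zeta$ concentrate at a Lebesgue point of $S$, and using \eqref{eq_ball} and the choice of $\eps$, we obtain
\begin{equation}\label{eq_pointwise}
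\dist\bigl(S(y),[0,T(y)]\bigr)\leq2\eta\quad\text{for almost every }y\in Q'.
\end{equation}

This construction is available for all sufficiently small balls centered at any point of $V$. By Vitali's covering theorem, we can choose finitely many disjoint balls $Q_l$, and then the balls $Q'_l$, so that $V-\bigcup Q'_l$ has arbitrarily small measure. Let $\gamma_k$ be the sum of the corresponding forms $\gamma^{r_k}$, where $r_k\to0$. Every limit point $S$ as in the statement satisfies \eqref{eq_pointwise} on each $Q'_l$. It also satisfies $0\leq S\leq T$, so $|S|$ is bounded by a constant depending only on $T$. If $V-\bigcup Q'_l$ is small enough, its contribution to the integral is at most $\eta|V|$.
\end{proof}

\section{Existence of locally extremal currents}

We return to the manifold $X$. Fix a countable basis of open sets consisting of coordinate balls $B$, each relatively compact in its chart. For each $B$, fix a countable dense family of test $(q,q)$-forms supported in $B$. If $\phi,\psi$ belong to this family and $T\in\cT$, set
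\[D_{B,\phi,\psi}(T)=\sup\Bigl\{\bigl|\langle S,\phi\rangle\langle T,\psi\rangle-\langle S,\psi\rangle\langle T,\phi\rangle\bigr|~;~S\text{ closed on }B,\ 0\leq S\leq T\Bigr\}.\]
The compactness argument of Lemma \ref{lem_usc} shows that this function is upper semicontinuous on $\cT$.

A current $T$ is locally extremal if and only if
\begin{equation}\label{eq_gdelta}
\|T\|_B>0\quad\text{and}\quad D_{B,\phi,\psi}(T)<1/k\quad\text{for all }B,\phi,\psi\text{ and all }k\geq1.
\end{equation}
Indeed, these conditions say that $T$ is extremal on each $B$. If they hold and $S$ is closed on a domain $U$ with $0\leq S\leq T$, then $S=c_BT$ on each $B\subset U$. The constants agree on overlapping balls because $T$ has full support, so they are all equal. Each condition in \eqref{eq_gdelta} is open. The locally extremal currents therefore form a $G_\delta$ subset of $\cT$.

\begin{proposition}\label{prop_dense}
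For each triple $(B,\phi,\psi)$, there is a constant $C$ with the following property. Let $T\in\cT$ be smooth and strictly positive near the closure of a domain $V\subset B$. Let $\cU$ be a neighborhood of $0$ in $\cE$ and let
\[M>C\,\|T\|_B\,\|T\|_{B-V}.\]
Then there is a smooth form $\gamma\in\cU$, with compact support in $V$, such that $T+\ddc\gamma$ is strictly positive on $V$ and $D_{B,\phi,\psi}(T+\ddc\gamma)<M$.
\end{proposition}

\begin{proof}
Suppose that there is no such form. By Proposition \ref{prop_rho}, Lemma \ref{lem_key} applies to $T$ on $V$ for every $\eta>0$. The forms $\gamma_k$ that it provides eventually belong to $\cU$, so that $D_{B,\phi,\psi}(T+\ddc\gamma_k)\geq M$. Choose currents $S_k$ on $B$ that realize these suprema up to $1/k$. Pass to a limit point as $k\to+\infty$, and then as $\eta\to0$. As in the proof of Proposition \ref{prop_rho}, we obtain a closed current $S$ on $B$ such that $0\leq S\leq T$,
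\begin{equation}\label{eq_det}
\bigl|\langle S,\phi\rangle\langle T,\psi\rangle-\langle S,\psi\rangle\langle T,\phi\rangle\bigr|\geq M,
\end{equation}
and $S=cT$ on $V$ for some measurable function $c:V\to[0,1]$.

Since $S$ and $T$ are closed, $\partial c\wedge T=0$ on $V$ in the sense of currents. Now $T$ is strictly positive and $p\leq n-1$, so $i\xi\wedge\bar\xi\wedge T\neq0$ for every nonzero $(1,0)$-covector $\xi$. The bundle map $\xi\mapsto\xi\wedge T$ is thus injective and has a smooth left inverse. Hence $\partial c=0$. As $c$ is real and $V$ is connected, $c$ is constant.

The left side of \eqref{eq_det} does not change when $S$ is replaced by $S-cT$. This current is carried by $B-V$, and its coefficients are dominated by a constant times the trace measure of $T$. The left side of \eqref{eq_det} is theref at most $C\|T\|_B\|T\|_{B-V}$, where $C$ depends only on $(B,\phi,\psi)$. This contradicts the choice of $M$.
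\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
The space $\cP$ is completely metrizable, and $\gamma\mapsto\Omega+\ddc\gamma$ maps it continuously to $\cT$. Each condition in \eqref{eq_gdelta} thus defines an open subset of $\cP$. The smooth forms $\gamma$ for which $\Omega+\ddc\gamma$ is strictly positive are dense in $\cP$. They satisfy the first condition. By Proposition \ref{prop_dense} with $V=B$, each of them is a limit of such forms satisfying any given condition of the second kind. All these open sets are therefore dense, and Baire's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_stein}]
Theorem \ref{th_main} shows that every smooth closed strictly positive form is a limit of locally extremal currents. It remains to check that these forms are dense in $\cT$. Let $T\in\cT$.

If $(X,\omega)$ is compact homogeneous K\"ahler, average $T$ over the automorphism group with a smooth density concentrated near the identity, and add a small multiple of $\omega^p$.

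If $X$ is Stein, embed it in some $\C^N$ and let $\pi$ be a holomorphic retraction of a neighborhood of $X$ onto $X$. Let $u$ be a smooth strictly plurisubharmonic exhaustion function, let $c$ be a large number and set $U=\{u<c+2\}$. Convolving $\pi^*T$ in $\C^N$ and restricting to $U$, we get smooth closed strongly positive forms $T^\tau$ on $U$. They are averages of pullbacks of $T$ by the maps $x\mapsto\pi(x+v)$ with $|v|\leq\tau$. So they are cohomologous to $T$ on $U$, and tend to $T$ as $\tau\to0$.

Let $\theta$ be a smooth closed $(p,p)$-form on $X$ cohomologous to $T$. On the Stein manifold $U$, exact $(p,p)$-forms are $\ddc$-exact, so $T^\tau=\theta+\ddc\sigma$ with $\sigma$ smooth. Let $\chi$ have compact support in $U$ and equal $1$ near $\{u\leq c+1\}$. Let $h$ be a smooth convex increasing function with $h'=\eps$ on $(-\infty,c]$. If $h'$ grows fast enough on $[c,+\infty)$, the closed form
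\[\theta+\ddc(\chi\sigma)+\bigl(\ddc(h\circ u)\bigr)^p\]
is strictly positive on $X$. On $\{u<c\}$, it equals $T^\tau+\eps^p(\ddc u)^p$. Since $c$ can be taken large and then $\tau,\eps$ small, such forms approximate $T$.
\end{proof}

\section{Bidegree $(1,1)$}

In this section, $(X,\omega)$ is compact K\"ahler and $p=1$. Masses are computed with respect to $\omega$. We write $\nu(T,D)$ for the generic Lelong number of $T$ along a prime divisor $D$, and we set
\[{\rm div}(T)=\sum_D\nu(T,D)\,\|[D]\|_X.\]
We use three known results.
\begin{itemize}
\item (Siu \cite{siu}.) The current $T-\sum_D\nu(T,D)[D]$ is positive and gives no mass to proper analytic subsets.
\item (Boucksom \cite[\S3]{bo}.) A big and modified nef class contains a positive current $T_{\min}$ with ${\rm div}(T_{\min})=0$.
\item (Demailly \cite{d2}, see also \cite[Theorem 3.2]{dp}.) Every K\"ahler current $T$ is a limit of cohomologous K\"ahler currents that are smooth outside a proper analytic subset and whose Lelong numbers do not exceed those of $T$.
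\end{itemize}

\begin{proof}[Proof of Theorem \ref{th_kahler}]
Let $\beta$ be big and modified nef. The set $\cT_\beta$ of positive currents in $\beta$ is compact and metrizable, and its elements have the same mass. Fix a K\"ahler current $T_0\in\cT_\beta$. K\"ahler currents are dense in $\cT_\beta$, so the conditions $\|T\|_B>0$ define dense open sets. Let us show that the same holds for the conditions $D_{B,\phi,\psi}(T)<1/k$.

Let $T\in\cT_\beta$. Write $T=\theta+\ddc u$ and $T_{\min}=\theta+\ddc u_{\min}$ with $\theta$ smooth. The currents
\[(1-s)\bigl(\theta+\ddc\max(u,u_{\min}-1/s)\bigr)+sT_0\]
are K\"ahler currents and tend to $T$ as $s\to0$. Their generic Lelong number along any prime divisor $D$ is at most $s\,\nu(T_0,D)$. By Demailly's theorem, $T$ is thus a limit of K\"ahler currents $T'\in\cT_\beta$, each smooth outside a proper analytic set $Z$, such that
\[\|T'\|_Z\leq{\rm div}(T')\longrightarrow0.\]
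The open set $B-Z$ is connected. Exhausting it by relatively compact domains $V$, we can make $\|T'\|_{B-V}$ arbitrarily close to $\|T'\|_{B\cap Z}$. Proposition \ref{prop_dense} then gives elements of $\cT_\beta$ as close to $T$ as we wish, on which $D_{B,\phi,\psi}<1/k$. By Baire's theorem, the locally extremal currents form a dense $G_\delta$ subset of $\cT_\beta$.

Conversely, let $T$ be extremal. By Siu's theorem, either ${\rm div}(T)=0$, in which case its class is modified nef, or $T=c[D]$ for a prime divisor $D$. Suppose that we are in the second case and that the class $\beta$ of $T$ is big. Write a K\"ahler current in $\beta$ as $c'[D]+R$ with $\nu(R,D)=0$. Then $R$ is a nonzero positive current in the class $(c-c')\{D\}$, so $c'<c$. Thus $\beta$ contains a positive multiple of $R$, which has no generic Lelong number along $D$. It also contains $c[D]$, which has none along any other prime divisor. Hence $\beta$ is modified nef. This proves the first assertion.

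We turn to the second. Positive multiples of prime divisors are extremal. If the class of $T\in\cT$ is modified nef, then that of $T+\eps\omega$ is big and modified nef. By the first assertion, $T+\eps\omega$ is a limit of extremal currents, and so is $T$.

In the other direction, let $T$ be a limit of extremal currents $T_k$, and suppose that $T$ is not a positive multiple of a prime divisor. We may assume that $T\neq0$. Fix a prime divisor $D$. For large $k$, the current $T_k$ is not a multiple of $[D]$, so $\nu(T_k,D)=0$ by extremality. Given $\eps>0$, the class $\{T\}-\{T_k\}+\eps\{\omega\}$ contains a K\"ahler form $\omega_k$ when $k$ is large. Then $T_k+\omega_k$ is a positive current in $\{T\}+\eps\{\omega\}$ with zero generic Lelong number along $D$. The class of $T$ is therefore modified nef.
\end{proof}

\begin{thebibliography}{DM}

\bibitem[AB]{ab} K. Adiprasito and F. Babaee, {\em Convexity of complements of tropical varieties, and approximations of currents}, Math. Ann. 373 (2019).

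\bibitem[Ba]{ba} F. Babaee, {\em Complex tropical currents, extremality, and approximations}, preprint (2014).

\bibitem[BH]{bh} F. Babaee and J. Huh, {\em A tropical approach to a generalized Hodge conjecture for positive currents}, Duke Math. J. 166 (2017).

\bibitem[Bo]{bo} S. Boucksom, {\em Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[DM]{dm} B. Dacorogna and P. Marcellini, {\em Implicit partial differential equations}, Birkh\"auser (1999).

\bibitem[D1]{d1} J.-P. Demailly, {\em Courants positifs extr\'emaux et conjecture de Hodge}, Invent. Math. 69 (1982).

\bibitem[D2]{d2} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[D3]{d3} J.-P. Demailly, {\em Complex analytic and differential geometry}, Institut Fourier, Grenoble (2012).

\bibitem[DP]{dp} J.-P. Demailly and M. P\u aun, {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

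\bibitem[DS]{ds} T.-C. Dinh and N. Sibony, {\em Super-potentials of positive closed currents, intersection theory and dynamics}, Acta Math. 203 (2009).

\bibitem[Du]{du} R. Dujardin, {\em Wermer examples and currents}, Geom. Funct. Anal. 20 (2010).

\bibitem[G]{g} V. Guedj, {\em Courants extr\'emaux et dynamique complexe}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[K]{k} B. Kirchheim, {\em Rigidity and geometry of microstructures}, Lecture Notes 16, Max Planck Institute, Leipzig (2003).

\bibitem[L]{l} P. Lelong, {\em \'El\'ements extr\'emaux sur le c\^one des courants positifs ferm\'es}, S\'eminaire Pierre Lelong 1971--1972, Lecture Notes in Math. 332, Springer (1973).

\bibitem[S]{s} N. Sibony, {\em Dynamique des applications rationnelles de $\P^k$}, Panoramas et Synth\`eses 8, Soc. Math. France (1999).

\bibitem[Siu]{siu} Y.-T. Siu, {\em Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974).

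\end{thebibliography}

\end{document}
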